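# Gaussian maps and extensions of singular canonical curves in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C\subset\mathbf P^{g-1}$ be a canonically embedded integral curve of genus $g\ge7$ and Clifford index greater than $2$, with arbitrary Gorenstein singularities, over an algebraically closed field of any characteristic. We prove that $C$ is $r$-extendable if and only if its Gaussian map has corank at least $r$, and that its extensions other than cones are the linear sections of a single one. The analogous statements hold for $K3$ surfaces, and for every non-conical variety with such a curve section. The proof shows that the obstructions already vanish on a general hyperplane section of $C$.

&nbsp;

A variety $X\subset\mathbf P^N$ is *$r$-extendable* if it is cut out by $\mathbf P^N$ on a variety of dimension $\dim X+r$ in $\mathbf P^{N+r}$ which is not a cone. To first order, extensions are counted by
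$$\alpha(X)=h^0(N_{X/\mathbf P^N}(-1))-N-1 .$$
For smooth non-degenerate complex varieties other than quadrics, Lvovski [Lv] proved that $r\le\alpha(X)$ provided $\alpha(X)<N$. For a smooth complex canonical curve, $\alpha$ is the corank of the Wahl map, and there is a converse.

**(0.1) Theorem** (Ciliberto–Dedieu–Sernesi [CDS, Thm. 2.1]). *Let $C$ be a smooth complex canonical curve of genus $g\ge11$ with $\operatorname{Cliff}(C)>2$. If its Wahl map has corank at least $r+1$, then $C$ has a normal, arithmetically Gorenstein $(r+1)$-extension which is not a cone. The converse holds if $g\ge22$ and $C$ is a hyperplane section of a smooth $K3$ surface.*

The same article constructs a universal extension and treats complex $K3$ surfaces. It builds on Wahl's integration of ribbons [W], which requires the following vanishing, conjectured in [W].

**(0.2) Theorem** (Arbarello–Bruno–Sernesi [ABS]). *For $C$ as in (0.1), one has $H^1(\mathcal I_C^2(j))=0$ for all $j\ge3$.*

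Later work deals with general $K3$ curves of genus $7$ to $10$ [CD] and with $K3$ surfaces with canonical singularities [DS]; see [Lo] for a survey. Arbarello, Bruno and Lelli-Chiesa [ABL] recently gave a new proof of Wahl's theorem, assuming the same vanishing. All these results rest on smooth complex curves. The proof of (0.2) uses a plane model with only double points, supplied by a theorem of Voisin [V].

We show that both directions of (0.1) hold in every characteristic and with arbitrary Gorenstein singularities. The bounds $g\ge11$ and $g\ge22$ and the $K3$ hypothesis are not needed. The analogous statement holds in every dimension.

We do not use (0.2). We prove instead that the cone over a general hyperplane section of $C$ has no obstructions in degrees $\le-2$. An obstruction assigns to each point of the section a linear form on the quadrics singular at that point, and Plücker relations force these forms to glue.

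The passage from graded deformations to extensions follows Pinkham [P], Wahl [W] and [CDS]. The coordinates are Petri's, and the analysis of linear syzygies of small rank is in the manner of Schreyer [Sc]. Lemma (5.1) adapts an argument of Green and Lazarsfeld [GL]. Cones over such point sets are also used, for reconstruction problems over $\mathbf C$, by Ríos Ortiz [RO].

The results are stated in §2. Section 3 reduces them to a vanishing theorem, which is proved in §§4–6.

## 1 – Notation and conventions

The ground field $\mathbf k$ is algebraically closed, of any characteristic. Varieties are integral and projective, and intersections are scheme-theoretic. The normal sheaf of a subscheme $Z$ is $N_Z=\mathcal Hom(\mathcal I_Z,\mathcal O_Z)$. We abbreviate arithmetically Cohen–Macaulay to ACM.

An *$r$-extension* of $X\subset\mathbf P^N$ is a variety $Y\subset\mathbf P^{N+r}$ of dimension $\dim X+r$ with $Y\cap\mathbf P^N=X$. Two extensions are *equivalent* if they differ by a projectivity which is the identity on $\mathbf P^N$.

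A *canonical curve* is an integral Gorenstein curve $C$ of arithmetic genus $g$, embedded by $|\omega_C|$. Its *Clifford index* is the minimum of $g+1-h^0(F)-h^1(F)$ over the torsion-free sheaves $F$ of rank one with $h^0(F),h^1(F)\ge2$. Whenever we write $\operatorname{Cliff}(C)>2$ it is understood that $g\ge7$; for smooth curves this is automatic.

The *Gaussian map* of $C$ is
$$\Phi_C:\ \ker\bigl(H^0(\omega_C)^{\otimes2}\to H^0(\omega_C^2)\bigr)\longrightarrow H^0(\Omega^1_C\otimes\omega_C^2),\qquad \sum s_i\otimes t_i\longmapsto\sum s_i\,dt_i .$$
If $\operatorname{char}\mathbf k\ne2$, it has the same image as the Wahl map $s\wedge t\mapsto s\,dt-t\,ds$. In characteristic $2$ one must use $\Phi_C$, because $s\,dt-t\,ds=d(st)$.

## 2 – Main results

### Canonical curves

**(2.1) Theorem.** *Let $C$ be a canonical curve of genus $g$ with $\operatorname{Cliff}(C)>2$, and let $r\ge0$. The following are equivalent:*

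*(i) $\operatorname{cork}(\Phi_C)\ge r+1$;*

*(ii) $C$ is a linear section of an arithmetically Gorenstein variety $Y\subset\mathbf P^{g+r}$ of dimension $r+2$, not a cone, with $\omega_Y=\mathcal O_Y(-r)$;*

*(iii) $C$ is $(r+1)$-extendable.*

*If $C$ is smooth, all its extensions are normal.*

This follows from a description of all extensions, valid in every dimension.

**(2.2) Definition.** An extension $\widetilde X$ of $X\subset\mathbf P^N$ is *universal* if $\Lambda\mapsto\widetilde X\cap\Lambda$ is a bijection from the linear spaces containing $\mathbf P^N$ to the equivalence classes of extensions of $X$ which are not cones.

**(2.3) Theorem.** *Let $X$ be a canonical curve of Clifford index greater than $2$, or an extension of such a curve which is not a cone. Then $X$ has a universal extension, of dimension $\dim X+\alpha(X)$. In particular, $X$ is $r$-extendable if and only if $r\le\alpha(X)$.*

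*Proof of (2.3) and (2.1).* The curve is arithmetically Gorenstein by (4.4). By Corollary (6.6), its general hyperplane section has the vanishing property $(*)$ of (3.2). Lemmas (3.1) and (3.3) transfer this property to $X$, and Proposition (3.4) gives (2.3). Theorem (2.1) follows by Lemmas (3.1) and (3.5). ∎

Theorem (0.2) holds in the same generality; see (6.7) for the proof.

**(2.4) Theorem.** *If $C$ is a canonical curve with $\operatorname{Cliff}(C)>2$, then $H^1(\mathcal I_C^2(j))=0$ for all $j\ge3$.*

**(2.5) Remark.** Some condition on the Clifford index is needed, since first-order extensions of tetragonal curves can be obstructed [St]. Our proof uses integrality in an essential way, and we do not know whether (2.1) holds for reducible curves.

### $K3$ surfaces

The next statement extends [CDS, Thm. 2.18 and Cor. 2.8].

**(2.6) Theorem.** *Let $S\subset\mathbf P^g$ be a smooth $K3$ surface, embedded by a complete linear system, with an integral hyperplane section of Clifford index greater than $2$. Then $S$ has a universal extension, and $S$ is $r$-extendable if and only if $h^1(T_S(-1))\ge r$. Every hyperplane section $D\subset\mathbf P^{g-1}$ of $S$, even reducible or non-reduced, satisfies*
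$$\alpha(D)=h^1(T_S(-1))+1 .$$

*Proof.* Combine (2.3), (3.5) and part (b) of (3.3). ∎

## 3 – Extensions and deformations of cones

This section collects standard arguments, in a form which requires neither smoothness nor characteristic zero. We write $A_X$ for the homogeneous coordinate ring of $X$.

**(3.1) Lemma.** *Let $X\subset\mathbf P^N$ be an ACM variety of positive dimension, $Y$ an $r$-extension, and $t_1,\dots,t_r$ the equations of $\mathbf P^N$. Then $t_1,\dots,t_r$ is a regular sequence on $A_Y$, with quotient $A_X$. Hence, if $X$ is arithmetically Gorenstein with $\omega_X=\mathcal O_X(e)$, so is $Y$, with $\omega_Y=\mathcal O_Y(e-r)$. If $X$ is normal, so is $Y$.*

*Proof.* Let $r=1$. Since $X$ is ACM, the maps $H^1(\mathcal I_Y(j-1))\to H^1(\mathcal I_Y(j))$ are onto. These groups vanish for $j<0$, hence for all $j$. Thus $A_Y/(t_1)=A_X$.

For $r>1$ it suffices, by induction, to find a hyperplane $H\supset\mathbf P^N$ with $Y\cap H$ integral. A Noetherian local ring with a non-minimal principal prime ideal is a domain. Applying this repeatedly, we find that at each point of $X$ the local ring of $Y\cap H$ is a domain and that of $Y$ is Cohen–Macaulay. Every component of $Y\cap H$ contains $X$, for dimension reasons. So $Y\cap H$ is irreducible and generically reduced. Its embedded points are points of codimension $\ge2$ and depth $1$ of $Y$. There are finitely many such points and none lies on $X$, so a general $H$ avoids them.

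Normality follows from Serre's criterion, since $\operatorname{Sing}(Y)\cap\mathbf P^N\subset\operatorname{Sing}(X)$. ∎

**(3.2)** Let $A=P/I$ be a graded quotient of a polynomial ring. Let $R$ be the module of relations $\ker(P\otimes I_2\to P)$, and $R_0$ the submodule generated by the Koszul relations. If $I$ is generated by quadrics, the obstruction module of $A$ is
$$T^2_A=\operatorname{coker}\bigl(\operatorname{Hom}_P(P\otimes I_2,A)\to\operatorname{Hom}_P(R/R_0,A)\bigr),$$
see [Se, §3.1]. We consider the property
$$(*)\qquad I\text{ is generated by quadrics, and }\operatorname{Hom}_P(I,A)_{-j}=(T^2_A)_{-j}=0\text{ for all }j\ge2 .$$

**(3.3) Lemma.** *Let $A'=P[t]/I'$ be graded, with $t$ a non-zero-divisor of degree $1$ and $A'/(t)=A$.*

*(a) If $A$ has property $(*)$, so does $A'$.*

*(b) If $A'$ has property $(*)$, then $\operatorname{Hom}(I',A')_{-1}\cong\operatorname{Hom}(I,A)_{-1}$.*

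*Proof.* (a) Generators and relations lift, so $I'/tI'=I$ and $R'/tR'=R$. Let $\varphi:R'/R'_0\to A'$ have degree $-j\le-2$. Its reduction modulo $t$ extends to $P\otimes I_2$. After subtracting a lift of this extension we have $\varphi=t\varphi'$, with $\varphi'$ of degree $-j-1$. There are no homomorphisms of very negative degree, so $(T^2_{A'})_{-j}=0$ by descending induction. The argument for $\operatorname{Hom}(I',A')$ is the same.

(b) The sequence $0\to A'(-1)\to A'\to A\to0$ gives the exact sequence
$$\operatorname{Hom}(I',A')_{-2}\to\operatorname{Hom}(I',A')_{-1}\to\operatorname{Hom}(I,A)_{-1}\to(T^2_{A'})_{-2}.\qquad∎$$

**(3.4) Proposition.** *Let $X\subset\mathbf P^N=\mathbf P(V)$ be an ACM variety of positive dimension, not a cone, such that $A=A_X$ has property $(*)$. Then the map $V\to H^0(N_X(-1))$, $o\mapsto\partial_o$, is injective, and $X$ has a universal extension of dimension $\dim X+\alpha(X)$.*

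*Proof.* Since $A$ has depth at least $2$, we have $H^0(N_X(-1))=\operatorname{Hom}(I,A)_{-1}$. Let $\mathbf f$ be a basis of $I_2$. If $\partial_o\mathbf f=0$, then $\mathbf f(x+\epsilon o)=\mathbf f(x)+\epsilon^2\mathbf f(o)$. Translating the relations shows that $\mathbf f(o)\in\operatorname{Hom}(I,A)_{-2}=0$. As $X$ is not a cone, $o=0$.

Let $\mathbf f_1,\dots,\mathbf f_\alpha$ be a basis of a complement of $V$ in $\operatorname{Hom}(I,A)_{-1}$. The equations $\mathbf f+\sum t_i\mathbf f_i$ define a flat family over $\mathbf k[t]/(t)^2$. The obstruction to lifting it homogeneously from $\mathbf k[t]/(t)^j$ to $\mathbf k[t]/(t)^{j+1}$ has coefficients in $(T^2_A)_{-j}=0$. The equations and the generating relations have bounded degree, so the lifting process stops. We obtain quadrics
$$\mathbf F(x,t)=\mathbf f(x)+\sum t_i\mathbf f_i(x)+\mathbf h(t)$$
to which all relations among the $\mathbf f$ lift. Thus the $t_i$ form a regular sequence modulo $\mathbf F$, with quotient the domain $A$. So $\mathbf F$ defines an extension $\widetilde X$, and its sections by linear spaces containing $\mathbf P^N$ are extensions too.

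None of these sections is a cone. Indeed, a vertex $(o,\tau)$ would give $\partial_o\mathbf f+\sum\tau_i\mathbf f_i=0$. Then $\tau=0$, and $X$ would be a cone.

Let $Y$ be any $r$-extension. By (3.1) it has equations $\mathbf f+\sum_{i=1}^r t_i\mathbf g_i+\mathbf h'(t)$, flat over $\mathbf k[t]$, with $\mathbf g_i\in\operatorname{Hom}(I,A)_{-1}$. After a substitution $x\mapsto x+\sum t_io_i$, the $\mathbf g_i$ lie in the chosen complement. They then define a linear map $\kappa:\mathbf k^r\to\mathbf k^\alpha$, whose image depends only on the equivalence class of $Y$.

The equations of $Y$ and $\mathbf F(x,\kappa(t))$ define flat families which agree to first order. Their difference has coefficients in $\operatorname{Hom}(I,A)_{-2}=0$, so they coincide. If $\kappa$ has a kernel, $Y$ is a cone. Otherwise $Y$ is the section of $\widetilde X$ determined by the image of $\kappa$. ∎

**(3.5) Lemma.** *For $C$ as in (2.1), $\alpha(C)=\operatorname{cork}(\Phi_C)$. For $S$ as in (2.6), $\alpha(S)=h^1(T_S(-1))$.*

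*Proof.* By (3.4), $\alpha$ is the dimension of the cokernel of $V\to H^0(N(-1))$.

The map $\Phi_C$ is, up to sign, $H^0(\Omega^1_{\mathbf P}|_C(2))\to H^0(\Omega^1_C(2))$. The kernel of $\Omega^1_{\mathbf P}|_C\to\Omega^1_C$ is $\mathcal I_C/\mathcal I_C^2$ modulo torsion. By Serre duality, $\operatorname{coker}(\Phi_C)$ is therefore dual to the cokernel of $H^0(T_{\mathbf P}|_C(-1))\to H^0(N_C(-1))$. The source is $V$, by the Euler sequence and (4.4).

For $S$, the Euler sequence gives $H^0(T_{\mathbf P}|_S(-1))=V$ and $H^1(T_{\mathbf P}|_S(-1))=0$. Conclude with the normal sequence. ∎

## 4 – The general hyperplane section

From now on $C$ is a canonical curve with $\operatorname{Cliff}(C)>2$, and $n=g-2\ge5$. We let $H\cong\mathbf P^n$ be a general hyperplane, with equation $\eta$. It meets $C$ transversally in a set $\Gamma$ of $2n+2$ smooth points.

**(4.1)** For a non-constant $u\in\mathbf k(C)$, set
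$$W_u=\{(y,z)\in H^0(\omega_C)^{\oplus2}: z=uy\}.$$
The sheaf $F=\mathcal O_C+u\mathcal O_C$ has $h^0(F)\ge2$ and $h^1(F)=\dim W_u$. Hence
$$\dim W_u\le g-4. \tag{4.1.1}$$

**(4.2) Uniformity.** Let $j\le g-1$. The tuples $(p_1,\dots,p_j,H)$, with the $p_i$ linearly independent smooth points of $C$ lying on $H$, form an irreducible variety. It is generically finite over the space of hyperplanes. So for general $H$, a constructible condition holds for all independent ordered $j$-tuples in $\Gamma$, or for none. We apply this to finitely many conditions.

**(4.3) Lemma.** *The set $\Gamma$ is in linearly general position in $H$.*

*Proof.* We first show that $C$ is not strange. Suppose that all its tangent lines pass through a point. The projection from that point is inseparable, so its image is a non-degenerate curve of degree $\le g-1$ in $\mathbf P^{g-2}$. By Clifford's theorem and Riemann–Roch, there are two cases. Either the normalization of the image is elliptic and the hyperplane series is complete, or it is rational and the series has codimension $\le1$ in the complete one. A function $u$ of degree $2$, resp. $1$, on that curve has $\dim W_u\ge g-3$, contrary to (4.1.1).

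For curves which are not strange the lemma is due to Rathmann [Ra]; we recall an argument. Let $m\ge3$ be the least size of a dependent subset of $\Gamma$, and suppose $m\le g-1$. By uniformity, $m-1$ general points of $C$ occur in a relation $\sum_{i=1}^mc_ip_i=0$ among smooth points, with all $c_i\neq0$.

These $m$-tuples form a family of dimension at least $m-1$. A tangent vector $(\tau_i)$ to it satisfies $\sum c_i\tau_ip_i'\in\langle p_1,\dots,p_m\rangle$. So the tangent lines at the $p_i$ span a vector space of dimension at most $m$. But two general tangent lines are skew, as $C$ is neither plane nor strange. Hence $m-1$ general tangent lines span a vector space of dimension at least $m+1$, a contradiction. ∎

**(4.4)** It follows that any $2n+1$ points of $\Gamma$ impose independent conditions on quadrics, and that all of them do on cubics. Therefore
$$h^0(\omega_C^j)\ \ge\ \dim(A_C)_j\ \ge\ \sum_{i\le j}\dim(A_\Gamma)_i\ \ge\ h^0(\omega_C^j),$$
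and equality holds throughout. Thus $A_C=\bigoplus H^0(\omega_C^j)$ is Gorenstein, and $A_\Gamma=A_C/(\eta)$ has Hilbert function $1,\,n+1,\,2n+1,\,2n+2,\dots$

We write $A_\Gamma=P/I$, and use the notation $R$ of (3.2). The values of quadrics on $\Gamma$ satisfy one linear relation, with no zero coefficient. We choose vectors representing the points so that
$$\sum_{p\in\Gamma}q(p)=0\qquad\text{for all }q\in P_2. \tag{4.4.1}$$

Set $\mathcal Q=I_2$, a space of dimension $\binom n2$. Its non-zero elements are irreducible, by (4.3). For $\Sigma\subset\Gamma$, let $\mathcal Q_\Sigma$ be the subspace of quadrics singular at each point of $\Sigma$. Every element of $\mathcal Q$ lifts uniquely to a quadric containing $C$. By transversality, the lift of an element of $\mathcal Q_\Sigma$ is still singular along $\Sigma$.

For $\sigma=\sum a_i\otimes f_i\in P\otimes\mathcal Q$, put $\sigma(p)=\sum a_i(p)f_i$. Differentiating $\sum a_if_i=0$ gives
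$$\sigma(p)\in\mathcal Q_p\qquad\text{for }\sigma\in R,\ p\in\Gamma. \tag{4.4.2}$$

**(4.5) Petri coordinates.** A *frame* is an ordered $n$-tuple $p_1,\dots,p_n$ of distinct points of $\Gamma$. Take coordinates $x_1,\dots,x_n,s$ on $H$ with $x_i(p_j)=\delta_{ij}$ and $s(p_j)=0$. The form $s$ vanishes at no other point of $\Gamma$. Restriction to $s=0$ is injective on $\mathcal Q$. So, by dimension, $\mathcal Q$ has a basis
$$f_{ij}=f_{ji}=x_ix_j+s\,b_{ij}\qquad(i\ne j),$$
with $b_{ij}$ linear.

For distinct $i,j,k$ put $\rho_{ijk}=b_{ij}(p_k)$. Applying (4.4.1) to $b_{ij}x_k$ gives
$$\rho_{ijk}=\sum_{s(p)\ne0}\frac{x_ix_jx_k}{s}(p),$$
so $\rho_{ijk}$ is symmetric in its three indices. Reading off the coefficient of $x_l$, we find
$$\sum c_{ij}f_{ij}\in\mathcal Q_{p_l}\iff c_{lj}=0\text{ for all }j,\ \text{ and }\ \sum c_{ij}\rho_{ijl}=0. \tag{4.5.1}$$

## 5 – Singular quadrics

**(5.1) Lemma.** *For distinct $p,q\in\Gamma$, one has $\dim\mathcal Q_{\{p,q\}}=\binom{n-2}2-2$.*

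*Proof.* The line bundle $L=\omega_C(-p-q)$ is globally generated by (4.3), with $h^0(L)=g-2$ and $h^0(L^2)=3g-7$. The assertion amounts to the surjectivity of $\operatorname{Sym}^2H^0(L)\to H^0(L^2)$.

Suppose this fails. A non-zero linear form vanishing on the image defines a non-split extension
$$0\to\mathcal O_C(p+q)\to E\to L\to0$$
which is exact on global sections. So $\det E=\omega_C$ and $h^0(E)=g-1\ge6$. The bundle $E(-p-q)$ has two independent sections and determinant of positive degree. Hence it has a non-zero section $e$ vanishing at some point $w$ of $C$.

Let $F$ be the image of $e\wedge-:E\to\omega_C$. The kernel $F'$ consists of the rational multiples of $e$ which lie in $E$, so $F'\cong\mathcal Hom(F,\omega_C)$. Thus
$$h^0(F)+h^1(F)=h^0(F)+h^0(F')\ge g-1 .$$
Since $F\subset\mathfrak m_wL$, we have $h^0(F)\le g-3$, whence $h^1(F)\ge2$. The assumption on the Clifford index then forces $h^0(F)\le1$, so $h^0(F')\ge g-2$.

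As $h^0(\mathcal O_C(p+q))=1$, the map $F'\to L$ is non-zero. It is therefore injective, and bijective on global sections. Since $L$ is globally generated, it is an isomorphism. This splits the extension, a contradiction. ∎

**(5.2) Corollary.**

*(i) For distinct indices, $\rho_{ijk}\neq0$ and $\rho_{ijl}\rho_{ikm}\ne\rho_{ijm}\rho_{ikl}$.*

*(ii) A non-zero element of $\mathcal Q_{\{p_4,\dots,p_n\}}$ involves each of $f_{12},f_{13},f_{23}$. In particular this space has dimension at most $1$.*

*(iii) $\mathcal Q_{p_1}+\mathcal Q_{p_2}+\mathcal Q_{p_3}=\mathcal Q$.*

*(iv) The ideal $I$ is generated by quadrics.*

*Proof.* By (5.1) and (4.5.1), the vectors $(\rho_{1jk})$ and $(\rho_{2jk})$, indexed by $3\le j<k\le n$, are independent. If one of the inequalities in (i) failed, it would fail for all choices of indices by uniformity. These vectors would then be zero or proportional. This proves (i), and (ii) follows by (4.5.1).

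We now have $\dim\mathcal Q_p=\binom{n-1}2-1$. Together with (5.1), this shows that $\mathcal Q_{p_1}+\mathcal Q_{p_2}$ is the hyperplane $c_{12}=0$. Likewise $\mathcal Q_{p_1}+\mathcal Q_{p_3}$ is the hyperplane $c_{13}=0$, whence (iii).

The minimal resolution of $A_\Gamma$ is self-dual of length $n$, and ends with $P(-n-3)$. So (iv) amounts to the vanishing of
$$\operatorname{Tor}_{n-1}(A_\Gamma,\mathbf k)_n=\ker\Bigl(\textstyle\bigwedge^{n-2}P_1\otimes I_2\to\bigwedge^{n-3}P_1\otimes I_3\Bigr).$$
The contraction of an element of this kernel with $n-3$ points is a relation. By (4.4.2), its contraction with any set $\Sigma$ of $n-2$ points of $\Gamma$ lies in $\mathcal Q_\Sigma$, which is zero by (i). As $\Gamma$ spans $H$, the element is zero. ∎

**(5.3) Proposition.** *If $n\ge6$, then $\mathcal Q_\Sigma=0$ for every $\Sigma\subset\Gamma$ with $n-3$ elements.*

*Proof.* Suppose not. By uniformity and (5.2), each such $\mathcal Q_\Sigma$ is spanned by one quadric $Q_\Sigma$. We shall construct a function contradicting (4.1.1).

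*Step 1: a linear relation.* Let $T=\{p_5,\dots,p_n\}$, and $Q_i=Q_{T\cup\{p_i\}}$ for $1\le i\le4$. By (5.2), $\dim\mathcal Q_T\le4$ and $Q_1,Q_2,Q_3$ are independent.

Modulo $s$, the four cubics $x_iQ_i$ lie in the span of the four monomials $x_ax_bx_c$ with $a<b<c\le4$. By (4.5.1) they are killed by the non-zero linear form $x_ax_bx_c\mapsto\rho_{abc}$. So $\sum\lambda_ix_iQ_i=sQ'$, with the $\lambda_i$ not all zero. The left side vanishes on $\Gamma$, doubly at $p_1,\dots,p_4$ and triply along $T$. Hence $Q'\in\mathcal Q_T$.

Lifting to $\mathbf P^{g-1}$, we get $\sum\lambda_ix_iQ_i-sQ'=\eta Q''$. The quadric $Q''$ contains $C$ and is singular along $T$. We thus have a non-trivial linear relation among the elements of $\mathcal Q_T$, now regarded as quadrics containing $C$. Write it as
$$\sum_{i=1}^my_iG_i=0,\qquad m\le4,$$
with independent $G_i\in\mathcal Q_T$ and independent linear forms $y_i$ vanishing on $T$. By exactness of the Koszul complex, $G=My$, where $M$ is an alternating matrix of linear forms vanishing on $T$. Since the $G_i$ are irreducible, $m\ge3$.

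*Step 2: $m=3$.* Suppose $m=4$, so that the $G_i$ span $\mathcal Q_T$. The Pfaffian of $M$ vanishes on $C$, hence is a combination of the $G_i$. View $M$ as an element of $\bigwedge^2\mathbf k^4$ with linear coefficients, so that $G=\iota_yM$. For $\theta\in\bigwedge^3\mathbf k^4$, adding $\iota_y\theta$ to $M$ leaves $G$ unchanged and changes the Pfaffian by $\pm G\wedge\theta$. We may therefore assume that the Pfaffian is zero.

The values of $M$ then form a linear space of decomposable bivectors. Such a space lies in some $\bigwedge^2\mathbf k^3$ or in some $e\wedge\mathbf k^4$. In the first case the $G_i$ are dependent. In the second, three independent combinations of them are multiples of the linear form $\iota_ye$. Both are impossible.

*Step 3: a function attached to $T$.* The $G_i$ are thus the minors of a matrix
$$\begin{pmatrix}y_1&y_2&y_3\\ z_1&z_2&z_3\end{pmatrix}$$
of linear forms vanishing on $T$. On $C$ we have $z_i=u_Ty_i$ for a non-constant function $u_T$.

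At each $p\in\Gamma\setminus T$ the matrix has rank at most $1$, so two independent combinations of its columns vanish at $p$. Their determinant spans $\mathcal Q_{T\cup\{p\}}$. Hence $\langle G_1,G_2,G_3\rangle=\langle Q_1,Q_2,Q_3\rangle$. By the Hilbert–Burch theorem, the two rows span the linear relations among the $G_i$. So $u_T$ depends only on $T$, up to a Möbius transformation.

*Step 4: $u_T$ does not depend on $T$.* Being a $2\times2$ determinant, $Q_\Sigma$ is a cone over a smooth conic or over a smooth quadric surface. For $T\subset\Sigma$, the function $u_T$ comes from an isomorphism of the conic with $\mathbf P^1$, or from one of the two rulings of the surface. Now $\Sigma$ has $n-3\ge3$ subsets $T$ with $n-4$ elements, so two of them give the same function. By uniformity this holds for any two sets $T$ which differ in one point. Hence all the $u_T$ agree with a single function $u$, up to Möbius transformations.

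For every $T$, the space $W_u$ therefore has a $3$-dimensional subspace vanishing on $T$. No non-zero element of $W_u$ vanishes on all of $\Gamma$, since $u$ is not constant. So we can choose the $n-4$ points of $T$ successively, each imposing a new condition on $W_u$. This gives $\dim W_u\ge n-1=g-3$, contradicting (4.1.1). ∎

## 6 – Vanishing of the obstructions

By (4.4.1) and (4.4.2), evaluating relations with quadratic coefficients and then summing gives a complex
$$R_4\longrightarrow\bigoplus_{p\in\Gamma}\mathcal Q_p\longrightarrow\mathcal Q\longrightarrow0 .$$

**(6.1) Theorem.** *This complex is exact.*

Exactness on the right is part (iii) of (5.2). We treat $n=5$ in (6.2), and $n\ge6$ in (6.3)–(6.5).

**(6.2) The case $n=5$.** The kernel of the sum map has dimension $12\cdot5-10=50$. Moreover
$$\dim R_4\ge\dim(P_2\otimes\mathcal Q)-\dim I_4=210-114=96 .$$
The kernel of the first map is $R_4\cap(\mathcal Q\otimes\mathcal Q)$. Its dimension is $45+\delta$, where $\delta=\dim\ker(\operatorname{Sym}^2\mathcal Q\to P_4)$. So it suffices to prove $\delta\le1$.

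Setting $s=0$ shows that a quadratic relation among the $f_{ij}$ has the form $\sum q_{ij,kl}f_{ij}f_{kl}=0$, with $\{i,j\}$ and $\{k,l\}$ disjoint. Its coefficients are thus indexed by the edges of the Petersen graph. The coefficient of $x_i^2x_js$ gives $\sum_{kl}q_{ij,kl}\rho_{ikl}=0$, and similarly with $i$ and $j$ exchanged. Hence $\sum_{kl}q_{ij,kl}f_{kl}\in\mathcal Q_{\{p_i,p_j\}}$.

By part (ii) of (5.2), the three coefficients at a vertex of the graph are all zero or all non-zero. The graph is connected, so a relation is determined by one of its coefficients. Thus $\delta\le1$.

**(6.3) Plücker relations.** Assume from now on that $n\ge6$. Call a family $\phi=(\phi_p)_{p\in\Gamma}$ of linear forms on $\mathcal Q$ *balanced* if $\sum_p\phi_p(\sigma(p))=0$ for all $\sigma\in R_4$. For balanced $\phi$, we must find $h\in\mathcal Q^\vee$ which agrees with $\phi_p$ on $\mathcal Q_p$ for every $p$.

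Fix a frame, write $\phi_i=\phi_{p_i}$, and take distinct indices $i,j,k$. For $a=\sum_{l\ne i,j,k}a_lx_l$, set
$$f_{ai}=\sum_l a_lf_{li}=a\,x_i+s\,b_{ai},\qquad\rho_{ij}(a)=\sum_la_l\rho_{ijl},\qquad e_{ij}=x_ib_{aj}-x_jb_{ai}.$$
We have $s\,e_{ij}=x_if_{aj}-x_jf_{ai}$. So the quadric $e_{ij}$ vanishes on $\Gamma$, except at $p_i$ and $p_j$, where its values are $\rho_{ij}(a)$ and $-\rho_{ij}(a)$. The Plücker relation among the minors of
$$\begin{pmatrix}s&x_i&x_j&x_k\\-a&b_{ai}&b_{aj}&b_{ak}\end{pmatrix}$$
reads $e_{ij}f_{ak}+e_{jk}f_{ai}+e_{ki}f_{aj}=0$. Since $\phi$ is balanced,
$$\rho_{ij}(a)\,(\phi_i-\phi_j)(f_{ak})+\rho_{jk}(a)\,(\phi_j-\phi_k)(f_{ai})+\rho_{ki}(a)\,(\phi_k-\phi_i)(f_{aj})=0 .$$

By (5.3) and (4.5.1), $\rho_{ij},\rho_{jk},\rho_{ki}$ are independent linear forms in $a$. The last identity is therefore a combination of the Koszul relations among them. So there are unique constants $\gamma_i^{jk}=\gamma_i^{kj}$ with
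$$(\phi_i-\phi_j)(f_{ak})=\gamma_i^{jk}\rho_{ik}(a)-\gamma_j^{ik}\rho_{jk}(a). \tag{6.3.1}$$

**(6.4) Lemma.** *The constant $\gamma_i^{jk}$ depends only on $i$.*

*Proof.* After reordering the frame, it suffices to consider indices with $\{i,j,k,l\}=\{1,2,3,4\}$. Put $\mu_i=\rho_{jkl}\neq0$ and $T=\{p_5,\dots,p_n\}$.

*Step 1: four quadrics.* Formula (6.3.1) gives two expressions for $(\phi_i-\phi_j)(f_{kl})$. Comparing them shows that
$$d_{kl}=(\gamma_i^{jk}-\gamma_i^{jl})/\mu_i$$
does not change when $i$ and $j$ are exchanged. We have $d_{kl}=-d_{lk}$ and $d_{jk}+d_{kl}+d_{lj}=0$. So there is $v=(v_1,\dots,v_4)$, unique up to an additive constant, with
$$\gamma_i^{jk}-\gamma_i^{jl}=\mu_i(v_k-v_l).$$
We must show that $v$ is constant.

Fix $k$, take $a\in\langle x_5,\dots,x_n\rangle$, and add (6.3.1) for the pairs $(i,j)$, $(j,l)$, $(l,i)$. The left sides cancel. By (4.5.1), the resulting identity says that
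$$B_k:=\mu_i(v_j-v_l)f_{ik}+\mu_j(v_l-v_i)f_{jk}+\mu_l(v_i-v_j)f_{lk}\ \in\ \mathcal Q_T .$$
If $v_i=v_j\ne v_l$, then $B_k$ is a non-zero multiple of $\mu_if_{ik}-\mu_jf_{jk}$. This quadric is singular at $p_l$, contrary to (5.3). So if $v$ is not constant, its entries are distinct, and $B_1,B_2,B_3$ are independent.

Suppose that $v$ is non-constant for some frame and some balanced $\phi$. By uniformity, every frame admits such a $\phi$. The balanced families form a vector space, on which $v$ depends linearly. So we may fix one $\phi$ for which $v$ is non-constant in every frame.

*Step 2: a fixed net.* Fix $T$ and let $p_1,\dots,p_4$ vary. We claim that all the resulting $B_k$ lie in one $3$-dimensional space $U\subset\mathcal Q_T$.

Let $n\ge7$. The matrix $(\rho_{12m},\rho_{13m},\rho_{23m})_{m\ge4}$ has rank $3$, so by uniformity its minor with $m=5,6,7$ is non-zero. Hence $\dim\mathcal Q_T\le6-3$, and we take $U=\mathcal Q_T$.

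Let $n=6$. Then $\dim\mathcal Q_T=4$ by (5.1). Each $B_k$ has the form $f_{ak}$ with $\rho_{5k}(a)=\rho_{6k}(a)=0$, so $\phi_5-\phi_6$ kills it by (6.3.1). We take for $U$ the kernel of $\phi_5-\phi_6$ in $\mathcal Q_T$, and must check that it is not all of $\mathcal Q_T$. Otherwise, in a frame beginning with the two points of $T$, there would be constants $\beta_1,\beta_2$ with
$$(\phi_1-\phi_2)(f_{kl})=\beta_1\rho_{1kl}-\beta_2\rho_{2kl}\qquad(k,l\ge3).$$
This gives $\gamma_1^{23}=\gamma_1^{24}=\beta_1$. So $v_3=v_4$ in that frame, a contradiction.

*Step 3: the base locus of the net.* Project from $T$ to $\mathbf P^4$. The remaining points of $\Gamma$ map to a set $\Gamma'$ of $n+6$ points in linearly general position. Let $Z\supset\Gamma'$ be the base scheme of $U$.

Let $\Pi$ be the hyperplane spanned by four points $p_1,\dots,p_4$ of $\Gamma'$, with coordinates $y_i=\mu_ix_i$. The scheme $Z\cap\Pi$ is defined by the four equations
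$$y_k\bigl((v_j-v_l)y_i+(v_l-v_i)y_j+(v_i-v_j)y_l\bigr)=0 .$$
The second factor vanishes exactly when the points $(v_i,y_i),(v_j,y_j),(v_l,y_l)$ of the affine plane are collinear. If two coordinates of $y$ are non-zero, all four points $(v_i,y_i)$ must therefore be collinear. So $Z\cap\Pi$ consists of $p_1,\dots,p_4$ and the line $\ell_\Pi$ spanned by $(1,1,1,1)$ and $v$. It is generically reduced along $\ell_\Pi$. This line contains none of the four points, and lies in none of the planes spanned by three of them.

Keeping $p_1,p_2,p_3$ fixed, we obtain $n+3\ge9$ distinct lines on $Z$. A curve which is a complete intersection of three quadrics has degree $8$. So $Z$ has a component $Z_0$ of dimension at least $2$. For every $\Pi$, the intersection $Z_0\cap\Pi$ is supported on $\ell_\Pi$ and generically reduced. Hence $Z_0$ is a plane $\{l_1=l_2=0\}$, disjoint from $\Gamma'$.

Take independent quadrics $G=al_1+bl_2$ and $G'=a'l_1+b'l_2$ in $U$, and a point $p\in\Gamma'$. Adding multiples of $(l_2,-l_1)$ to $(a,b)$ and to $(a',b')$, we may assume that these four linear forms vanish at $p$. The quadric $ab'-a'b$ vanishes on $\Gamma'$ and is singular at $p$, so it is zero by (5.3). Thus $a'G=aG'$. As $G$ and $G'$ are irreducible and not proportional, $a=0$. But then $G=bl_2$ is reducible, a contradiction. ∎

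**(6.5) End of the proof of (6.1).** Write $\gamma_i=\gamma_i^{jk}$. By (6.3.1), the number
$$h(f_{kl})=\phi_i(f_{kl})-\gamma_i\rho_{ikl}$$
does not depend on $i\notin\{k,l\}$. This defines $h\in\mathcal Q^\vee$. By (4.5.1), $h$ agrees with $\phi_i$ on $\mathcal Q_{p_i}$ for every point of the frame. By part (iii) of (5.2), $h$ is determined by its restrictions to $\mathcal Q_{p_1},\mathcal Q_{p_2},\mathcal Q_{p_3}$. Varying the other points of the frame, we see that $h$ agrees with $\phi_p$ on $\mathcal Q_p$ for every $p\in\Gamma$. ∎

We return to arbitrary $n\ge5$.

**(6.6) Corollary.** *The ring $A=A_\Gamma$ has property $(*)$.*

*Proof.* The ideal is generated by quadrics, by (5.2). Near a vector $p\in\Gamma$, it is generated by $n$ of them with independent differentials. Locally, $R/R_0$ is then generated by the relations expressing the other quadrics in terms of these $n$. So $\sigma\mapsto\sigma(p)$ identifies the fibre of $R/R_0$ at $p$ with $\mathcal Q_p$.

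An element of $\operatorname{Hom}(I,A)_{-2}$ is thus a linear form on $\mathcal Q$ which kills every $\mathcal Q_p$. It is zero by (5.2). In lower degrees $\operatorname{Hom}(I,A)$ vanishes trivially.

A homogeneous $\varphi:R/R_0\to A$ gives linear forms $\phi_p$ on $\mathcal Q_p$ with $\varphi(\sigma)(p)=\phi_p(\sigma(p))$. They determine $\varphi$, since $A$ is reduced. If $\varphi$ has degree $-2$, then $\varphi(R_4)\subset A_2$. By (4.4.1), $\sum_p\phi_p(\sigma(p))=0$ for all $\sigma\in R_4$. By (6.1), the $\phi_p$ are the restrictions of a single $h\in\mathcal Q^\vee$. So $\varphi$ extends to $P\otimes\mathcal Q$, and $(T^2_A)_{-2}=0$.

Let $\varphi$ have degree $-j\le-3$, and let $p\in\Gamma$. Choose a linear form $x$ which vanishes at three other points of $\Gamma$ but not at $p$. The form $h$ attached to $x^{j-2}\varphi$ kills three of the spaces $\mathcal Q_q$, hence is zero. Therefore $\phi_p=0$ for every $p$, and $\varphi=0$. ∎

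**(6.7) Proof of Theorem (2.4).** The map $R_j\to\bigoplus\mathcal Q_p$ is onto for $j\ge5$. Indeed, by (5.2) and (6.1), every $Q\in\mathcal Q_p$ is the value at $p$ of some $\sigma\in R_4$ which vanishes outside $p$ and three other points. Multiply $\sigma$ by a power of a linear form vanishing at these three points but not at $p$.

Now let $\sum a_if_i$, with $f_i\in\mathcal Q$, be a form of degree $j\ge4$ on $H$ which is singular along $\Gamma$. The tensor $\tau=\sum a_i\otimes f_i$ has $\tau(p)\in\mathcal Q_p$ for all $p$, and $\sum_p\tau(p)=0$ if $j=4$. So there is $\sigma\in R_j$ with the same values as $\tau$ on $\Gamma$. Then $\tau-\sigma\in I\otimes\mathcal Q$, and the form lies in $I^2$.

Since $I_C$ maps onto $I$, the sequence
$$0\to\mathcal I_C^2(j-1)\to\mathcal I_C^2(j)\to\mathcal I_{\Gamma/H}^2(j)\to0$$
is exact on global sections for $j\ge4$. So $H^1(\mathcal I_C^2(j-1))$ injects into $H^1(\mathcal I_C^2(j))$ for all $j\ge4$, and Serre's vanishing theorem concludes the proof. ∎
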